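\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmnonnum}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{domanda}[thm]{Question}
\newenvironment{demo}{\noindent{\bf Proof: }}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\sys{{\rm Sys}}
\newcommand\leb{{\rm Leb}}
\newcommand\dist{{\rm dist}}
\newcommand\re{{\rm Re}\,}
\newcommand\im{{\rm Im}\,}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\te{\theta}
\newcommand\ep{\epsilon}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
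\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cN{{\mathcal N}}

\begin{document}

\title[Khinchin Theorem on fractals for i.e.t.s]{Khinchin Theorem on fractals for interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider interval exchange transformations (i.e.t.s) whose lengths are chosen according to a fractal measure. For every absolutely friendly measure we prove that almost every i.e.t. is uniquely ergodic, which answers a question of Minsky and Weiss for this class of measures. For a large class of self-similar measures of dimension greater than one we prove the full Khinchin dichotomy, and the equidistribution of almost every Teichm\"uller trajectory. For every admissible permutation, the class contains the measure under which the lengths are independent points of the middle-thirds Cantor set.
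\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Khinchin's Theorem determines how fast the orbits of a typical rotation return to their starting point, when typical refers to Lebesgue measure. Mahler asked how well the points of the middle-thirds Cantor set can be approximated, and this opened the study of rotation numbers which are typical for a fractal measure. Kleinbock, Lindenstrauss and Weiss \cite{klw} found the right exponent of approximation for all \emph{friendly} measures. For self-similar measures the exact dichotomy was proved under additional hypotheses by Khalil and Luethi \cite{kl}, and then in general in \cite{bhz}.

\begin{thmnonnum}[B\'enard-He-Zhang]
Let $\nu$ be a non-atomic self-similar measure on $\RR$ and $\varphi(n)$ be a positive non-increasing sequence. For $\nu$-almost every $\te$ the inequality $\dist(n\te,\ZZ)<\varphi(n)$ has finitely many solutions if $\sum\varphi(n)<\infty$, and infinitely many otherwise.
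\end{thmnonnum}

We prove results of both kinds for interval exchange transformations of every genus.

\subsection*{Interval exchange transformations}

Let $\cA$ be an alphabet with $d\geq2$ letters and $\pi=(\pi^t,\pi^b)$ be a pair of bijections from $\cA$ to $\{1,\dots,d\}$. We always assume that $\pi$ is \emph{admissible}: for $0<k<d$ the first $k$ letters of the two orders form different sets. For $\la\in\RR^d_+$, the i.e.t. $T=T_\la$ cuts the interval $I=(0,\sum\la_\xi)$ into pieces of lengths $\la_\xi$ in the order $\pi^t$, and translates them into the order $\pi^b$. The singularities of $T$ and of $T^{-1}$ are the points
$$
u^t_\al=\sum_{\pi^t(\xi)<\pi^t(\al)}\la_\xi
\quad\textrm{ and }\quad
u^b_\be=\sum_{\pi^b(\xi)<\pi^b(\be)}\la_\xi,
$$
where $\pi^t(\al)>1$ and $\pi^b(\be)>1$. A triple $(\be,\al,n)$ is a \emph{connection} if $T^nu^b_\be=u^t_\al$. Marchese \cite{mar} introduced the diophantine condition
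\begin{equation}\label{eqkhin}
|T^nu^b_\be-u^t_\al|<\varphi(n).
\end{equation}
Let $I(\be,\al,n)$ be the open interval between $T^nu^b_\be$ and $u^t_\al$. A triple which is not a connection is \emph{reduced} if none of the sets $T^{-k}I(\be,\al,n)$, $0\leq k\leq n$, contains a singularity of $T$ or of $T^{-1}$. As in \cite{mar}, we call $T$ \emph{mod$\,\varphi$-Diophantine} if finitely many triples satisfy (\ref{eqkhin}). We call it \emph{mod$\,\varphi$-Liouville} if for every pair $(\be,\al)$ infinitely many reduced triples $(\be,\al,n)$ satisfy (\ref{eqkhin}).

Masur \cite{mas82} and Veech \cite{vee82} proved that $T_\la$ is uniquely ergodic for Lebesgue almost every $\la$, and Marchese proved the Khinchin dichotomy for Lebesgue measure. Minsky and Weiss \cite{mw14} asked which properties of a measure on $\RR^d_+$ guarantee that almost every i.e.t. is uniquely ergodic.

\subsubsection*{Friendly measures}

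Throughout, $E$ denotes either $\RR^d$ or the affine hyperplane $\{\sum\la_\xi=1\}$, so that lengths may be normalized or not. Balls and hyperplanes are taken in $E$, and $L^{(\rho)}$ is the $\rho$-neighborhood of $L$.

\begin{defi}
A probability measure $\mu$ with compact support in $E\cap\RR^d_+$ is \emph{absolutely friendly} if there are $C_0,\kappa_0>0$ such that
\begin{equation}\label{eqfriendly}
\mu(B(\la,2\rho))\leq C_0\,\mu(B(\la,\rho)),
\qquad
\mu\big(B(\la,\rho)\cap L^{(\ep\rho)}\big)\leq C_0\,\ep^{\kappa_0}\mu(B(\la,\rho))
\end{equation}
for all $\la$ in the support, all small $\rho$, all $\ep>0$ and all affine hyperplanes $L$.
\end{defi}

The Hausdorff measure of an irreducible self-similar set with the open set condition satisfies (\ref{eqfriendly}), however small its dimension is \cite[Theorem 2.3]{klw}. So does every Ahlfors regular measure of dimension greater than $\dim E-1$.

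In \S\ref{sssusp} we recall the translation surface $X_\la$ which suspends $T_\la$. It belongs to a connected component $\cH$ of a stratum. We write $g_t$ for the Teichm\"uller flow and $\sys$ for the length of the shortest saddle connection.

\begin{thm}\label{thmfriendly}
Let $\pi$ be admissible and $\mu$ be absolutely friendly. There are $C,\kappa>0$ such that for all $t\geq0$ and $\ep>0$
\begin{equation}\label{eqnondiv}
\mu\{\la;\ \sys(g_tX_\la)<\ep\}\leq C\ep^\kappa.
\end{equation}
For $\mu$-almost every $\la$ the i.e.t. $T_\la$ is uniquely ergodic, and it is mod$\,\varphi$-Diophantine for $\varphi(n)=n^{-1}(\log(n+2))^{-5/\kappa}$.
\end{thm}

By Dirichlet's principle the power $n^{-1}$ cannot be improved.

\subsubsection*{Self-similar measures}

Let $0<r<1$ and let $\cD$ be a finite set of vectors such that the maps $z\mapsto rz+a$, $a\in\cD$, satisfy the open set condition. The associated \emph{digit measure} $\mu$ is the law of $\sum_{n\geq0}r^na_n$, where the $a_n$ are independent and uniform in $\cD$. Its dimension is $\log|\cD|/\log(1/r)$. A \emph{digit measure on $E$} is one whose support has affine span $E$ and which gives full measure to $\RR^d_+$.

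Let $\Omega$ be the antisymmetric matrix with $\Omega_{\xi\xi'}=1$ if $\pi^t(\xi)<\pi^t(\xi')$ and $\pi^b(\xi)>\pi^b(\xi')$, and with $\Omega_{\xi\xi'}=0$ if the two orders agree on $\xi,\xi'$. Its rank is $2g$, where $g$ is the genus of $X_\la$. Set $\te_\la(z)=\langle\la,\Omega z\rangle$.

\begin{defi}
A digit measure $\mu$ on $E$ is \emph{smooth for $\pi$} if, for $\mu$-almost every $\la$, the image of $\mu$ under $\te_\la$ has a density $p_\la$, and there is $N=N(\la)$ such that
\begin{equation}\label{eqsmooth}
\|p_\la(\cdot+s)-p_\la\|_{L^1}\leq N|s|^{1/N}
\quad\textrm{ for all }s\in\RR.
\end{equation}
\end{defi}

Our main result is the following dichotomy.

\begin{thm}\label{thmkhin}
Let $\mu$ be a digit measure which is smooth for $\pi$, and $\varphi(n)$ be a positive sequence.
\begin{itemize}
\item
If $\varphi(n)$ is non-increasing and $\sum\varphi(n)<\infty$, then $T_\la$ is mod$\,\varphi$-Diophantine for $\mu$-almost every $\la$.
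\item
If $n\varphi(n)$ is non-increasing and $\sum\varphi(n)=\infty$, then $T_\la$ is mod$\,\varphi$-Liouville for $\mu$-almost every $\la$.
\end{itemize}
\end{thm}

The divergent case rests on an equidistribution theorem.

\begin{thm}\label{thmequi}
Let $\mu$ be a digit measure which is smooth for $\pi$. For $\mu$-almost every $\la$ and every $F\in C_c(\cH)$ we have
$$
\lim_{t\to\infty}\frac1t\int_0^tF(g_sX_\la)\,ds=\int F\,dm,
$$
where $m$ is the Masur-Veech probability measure on the surfaces of $\cH$ with the same area as $X_\la$.
\end{thm}

A smooth measure has dimension at least one. In two natural situations, dimension greater than one is enough.

\begin{prop}\label{propsmooth}
A digit measure $\mu$ on $E$ is smooth for $\pi$ in each of the following cases.
\begin{itemize}
\item[(a)] The matrix $\Omega$ is invertible and $\dim\mu>1$.
\item[(b)] $\mu=\nu^{\otimes d}$, where $\nu$ is a digit measure on $[0,\infty)$ with $2g\dim\nu>1$.
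\end{itemize}
\end{prop}

Case (a) covers all permutations of surfaces with one singularity, for instance the symmetric permutation when $d$ is even. The threshold for the dimension does not grow with $d$. Case (b) contains Lebesgue measure on cubes, which is the setting of \cite{mar}. Since $2\log2/\log3>1$, it also gives the following.

\begin{cor}
Let $\pi$ be any admissible combinatorial datum, and let the lengths $\la_\xi$ be independent random points of the middle-thirds Cantor set, with its natural measure. Then $T_\la$ is almost surely uniquely ergodic, and the conclusions of Theorems \ref{thmkhin} and \ref{thmequi} hold.
\end{cor}

\subsection*{Some related results}

\subsubsection*{Measures on one-parameter families}

Earlier results for fractal measures concern parameters moving along a horocycle, or along a curve close to one. Veech \cite{vee99} proved unique ergodicity for almost every direction on a given surface, with respect to measures satisfying a decay condition. Minsky and Weiss proved quantitative non-divergence for horocycles \cite{mw02}, and applied it to measures on lines and curves of i.e.t.s whose tangent satisfies a positivity condition \cite{mw14}. These results do not apply to a general absolutely friendly measure, whose conditional measures on horocycles may be atoms. For Lebesgue measure on the directions of an arbitrary surface, equidistribution is due to Chaika and Eskin \cite{ce}, and the Khinchin dichotomy to Chaika \cite{cha} and to Marchese, Trevi\~no and Weil \cite{mtw}. Theorem \ref{thmequi} is a counterpart of the theorem of Simmons and Weiss \cite{sw} on the space of lattices.

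\subsubsection*{Methods}

The covering argument for Theorem \ref{thmfriendly} follows the scheme of \cite{km}, \cite{mw02} and \cite{klw}. That scheme needs short objects whose lengths are controlled on whole balls, and saddle connections break when $\la$ moves across horocycles. We use closed curves instead. Their horizontal variation is convex in $\la$; for train track coordinates this appears in \cite{mir}. A convex set which is thin in the direction of the horocycle is close to a hyperplane, and this is what (\ref{eqfriendly}) can exploit.

For Theorems \ref{thmkhin} and \ref{thmequi} we show that the Teichm\"uller flow collapses a small piece of $\mu$ onto a horocycle, along the kernel of $\te_\la$. A smooth projection then gives approximate invariance under the horocycle flow. Passing from such conditional statements to single trajectories by martingales is an idea of \cite{ce} and \cite{hs}. We use the measure classification of Eskin and Mirzakhani \cite{em}. Proposition \ref{propsmooth} adapts the convolution argument of Shmerkin \cite{sh14} and of Shmerkin and Solomyak \cite{ss}.

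\begin{domanda}
Do Theorems \ref{thmkhin} and \ref{thmequi} hold for all digit measures on $E$? Our method says nothing sharp below dimension one, where for rotations the answer is positive by \cite{bhz}. We also leave open whether Theorem \ref{thmfriendly} holds for measures which are friendly but not absolutely friendly.
\end{domanda}

\subsection*{Contents of this article}

\emph{Section 2} collects the facts on translation surfaces that we use. \emph{Section 3} proves Theorem \ref{thmfriendly}. \emph{Section 4} proves Theorem \ref{thmequi}; its main estimate is the approximate invariance in Proposition \ref{propinv}. \emph{Section 5} proves Theorem \ref{thmkhin}. \emph{Section 6}, which is independent of the others, proves Proposition \ref{propsmooth}.

\section{Background theory}

We fix a compact convex set $\cK\subset E\cap\RR^d_+$. The letters $C$ and $c$ denote positive constants, which may change from line to line and may depend on $\pi$, $\cK$ and $\mu$. All surfaces below have area in a fixed compact subinterval of $(0,\infty)$.

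\subsection{Suspensions}\label{sssusp}

Set $\tau_\xi=\pi^b(\xi)-\pi^t(\xi)$. Since $\sum\tau_\xi=0$, the vector $\tau$ is parallel to $E$. Concatenate the vectors $(\la_\xi,\tau_\xi)$ from the origin, in the order $\pi^t$ and in the order $\pi^b$. By admissibility the first broken line lies above $I$ and the second below. Gluing corresponding sides of the polygon that they bound gives the surface $X_\la$. The vertices give a finite set $\Sigma$, whose points we call singularities even when their angle is $2\pi$. The first return of the vertical flow to $I$ is $T_\la$.

The sides identify $H^1(X_\la,\Sigma;\RR)$ with $\RR^d$, and the periods of $X_\la$ are $\la+i\tau$. Up to sign, $\langle v,\Omega v'\rangle$ is the intersection pairing of the absolute parts of $v$ and $v'$. In particular $|\te_\la(\tau)|$ is the area of $X_\la$. With $g_t(x,y)=(e^tx,e^{-t}y)$ and $u_s(x,y)=(x+sy,y)$ we have
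$$
u_sX_\la=X_{\la+s\tau}
\quad\textrm{ and }\quad
g_tu_s=u_{se^{2t}}g_t.
$$

The horizontal separatrices cut the neighborhoods of the singularities into $d-1$ upward and $d-1$ downward half-discs. We label them by the letters $\be$ and $\al$, according to the point $u^b_\be$ or $u^t_\al$ where their vertical separatrix first meets $I$. A saddle connection has \emph{type} $(\be,\al)$ if it starts in the upward half-disc $\be$ and ends in the downward half-disc $\al$. It is \emph{clear} if it is the diagonal of an immersed rectangle, with horizontal and vertical sides, which meets $\Sigma$ only at the two ends of the diagonal.

\begin{lem}\label{lemtriples}
Let $\la\in\cK$ and suppose that $T_\la$ has no connections.
\begin{enumerate}
\item
For every triple and every $t$ we have
$\sys(g_tX_\la)\leq e^t|T^nu^b_\be-u^t_\al|+C(n+1)e^{-t}$.
\item
A clear saddle connection of type $(\be,\al)$ and holonomy $(x,y)$, with $|x|$ small and $y$ large, gives a reduced triple $(\be,\al,n)$ with $|T^nu^b_\be-u^t_\al|=|x|$ and $cy\leq n\leq Cy$.
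\item
A reduced triple with $|T^nu^b_\be-u^t_\al|$ small gives a saddle connection of type $(\be,\al)$.
\end{enumerate}
\end{lem}

\begin{demo}
For (1), follow the separatrix $\be$ up to $T^nu^b_\be$, move along $I$ to $u^t_\al$, and follow the separatrix $\al$. This path joins two singularities and has non-zero holonomy, so its length on $g_tX_\la$ is at least the systole.

In (2), the vertical sides of the rectangle lie on the separatrices $\be$ and $\al$. Hence the rectangle crosses $I$ along the intervals $T^{-k}I(\be,\al,n)$, $0\leq k\leq n$, for some $n$ comparable to $y$. If a crossing other than the last contained a point $u^t_\xi$, the rectangle would contain a singularity above that point. The last crossing is short and has $u^t_\al$ as an endpoint, so it contains no $u^t_\xi$ either. The points $u^b_\xi$ are excluded symmetrically. Conversely, in (3) the same intervals sweep out a strip between the two separatrices, which is such a rectangle when it is thin.
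\end{demo}

\subsection{Norms on cohomology}

We work in the universal cover $\widetilde\cH$ of the orbifold $\cH$. There the labels of half-discs and the identification of cohomology with $\RR^d$ extend by continuity, and the flows $g_t$ and $u_s$ lift. We write $\re Y$ and $\im Y$ for the horizontal and vertical periods of $Y$. A subset of $\widetilde\cH$ is \emph{bounded} if its image in $\cH$ is relatively compact.

For $v\in\CC^d$, the norm of Avila, Gou\"ezel and Yoccoz is
$$
\|v\|_Y=\sup_\zeta|v(\zeta)|/|\zeta|_Y,
$$
where $\zeta$ ranges over the saddle connections of $Y$ and $|\cdot|_Y$ denotes length. The associated Finsler distance $\dist$ is complete. Along a path of length $\ell$, the norms and the systole change by a factor at most $e^\ell$ (see \cite[\S2.2]{agy} and \cite[\S5]{ag}). It follows that for $\|v\|_Y\leq1/2$ the straight path in period coordinates is defined up to a surface $Y+v$, and $\dist(Y,Y+v)\leq2\|v\|_Y$. Conversely every $Y'$ with $\dist(Y,Y')\leq1/4$ has this form, with $\|v\|_Y\leq2\,\dist(Y,Y')$. Directly from the definition,
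\begin{equation}\label{eqnorms}
\|v\|_{g_tY}\leq e^{|t|}\|v\|_Y,
\quad
\|v\|_{u_sY}\leq(1+|s|)\|v\|_Y,
\quad
\|\re Y\|_Y\leq1,\quad\|\im Y\|_Y\leq1.
\end{equation}

A real class is \emph{balanced} at $Y$ if it has zero intersection with $\re Y$ and $\im Y$. Forni \cite[\S2]{for} proved that the logarithm of the Hodge norm of a balanced absolute class varies along $g_tY$ with speed at most $\Lambda(g_tY)$, where $\Lambda$ is continuous and $\Lambda<1$ everywhere.

\begin{lem}\label{lemforni}
For every closed bounded set $K$ there are $C,c>0$ with the following property. If $v$ is balanced at $Y$, and the trajectory from $Y$ to $g_tY$ spends time $\ell$ in $K$, then
$$
\|v\|_{g_tY}\leq Ce^{|t|-c\ell}\|v\|_Y.
$$
\end{lem}

\begin{demo}
By (\ref{eqnorms}) we may assume that $Y$ and $g_tY$ are in $K$. Choose $Y'=g_{t'}Y\in K$ which splits the time spent in $K$ into equal parts. On $K$ the Hodge norm is comparable to the quotient of $\|\cdot\|$ on absolute cohomology. By Forni's estimate we can write $v=v_1+v_2$, where $v_2$ has zero absolute part and
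$$
\|v_1\|_{Y'}\leq Ce^{|t'|-c\ell}\|v\|_Y,
\qquad
\|v_2\|_{Y'}\leq Ce^{|t'|}\|v\|_Y.
$$
The class $v_2$ is the coboundary of a function on $\Sigma$. On every surface of $K$ its norm is comparable to the oscillation of that function. Thus $\|v\|_{g_tY}\leq e^{|t-t'|}\|v_1\|_{Y'}+C\|v_2\|_{Y'}$, and we conclude because $|t-t'|\geq\ell/2$.
\end{demo}

\subsection{Counting and rigidity}

Let ${\rm Sc}(Y,R)$ be the number of saddle connections of length at most $R$, and $r_\vartheta$ be the rotation by $\vartheta$. We use two estimates of Eskin and Masur (see \cite[\S\S5--7]{ema} and \cite[\S2]{ath}). There are $p\in(1,2)$ and $\rho_0>0$ such that, for $t\geq0$,
$$
{\rm Sc}(Y,\rho_0)\leq C\,\sys(Y)^{-p},
\qquad
\int_0^{2\pi}\sys(g_tr_\vartheta Y)^{-p}d\vartheta\leq C\big(1+e^{-ct}\sys(Y)^{-p}\big).
$$

\begin{lem}\label{lemhoro}
There is $C$ such that, if $\ep\leq1$ and $\ep e^t\geq C\min\{1,\sys(Y)\}^{-C}$, then
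$$
\leb\{s\in[0,1];\ \sys(g_tu_sY)<\ep\}\leq C\ep^2.
$$
\end{lem}

\begin{demo}
Put $\rho=\min\{1,\sys(Y)\}$. A saddle connection with length in $[R/2,R]$, where $R\geq\rho_0$, is shorter than $\rho_0$ on $g_{\log(2R/\rho_0)}r_\vartheta Y$ for a set of $\vartheta$ of measure at least $cR^{-2}$. Hence the two estimates give ${\rm Sc}(Y,R)\leq C(R^2+R^{2-c}\rho^{-2})$ for $R\geq1$, with $c<1$.

Suppose that a saddle connection of holonomy $(x,y)$ is shorter than $\ep$ on some $g_tu_sY$. Then $|y|\leq\ep e^t$ and $|x+sy|\leq\ep e^{-t}<\rho/3$, so its length on $Y$ is at most $3|y|$. The set of such $s$ has measure at most $2\ep e^{-t}/|y|$. Summing over dyadic ranges of $|y|$ we get the bound
$$
C\ep e^{-t}\big(\ep e^t+(\ep e^t)^{1-c}\rho^{-2}+\rho^{-3}\big),
$$
which is at most $C\ep^2$ under our assumption.
\end{demo}

An \emph{affine invariant submanifold} is a closed, properly immersed submanifold of $\cH$, invariant under ${\rm GL}^+(2,\RR)$, each local branch of which is an open subset of a space $W\otimes\CC$ with $W\subset\RR^d$ linear. Every ergodic probability measure invariant under $g_t$ and $u_s$ is the natural measure on a level set of the area in such a submanifold \cite[Theorem 1.4]{em}. There are countably many such submanifolds \cite[Proposition 2.16]{emm}. These statements allow marked points, as one sees by passing to a cover branched over them.

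\section{Short curves and friendly measures}

In this section a \emph{curve} is the isotopy class of a simple closed curve in the complement of $\Sigma$ which does not bound a disc containing at most one singularity. Its length $|\ga|_Y$ is the infimum of the lengths of its representatives. This infimum is attained by a concatenation of saddle connections, so $|\ga|_Y\geq\sys(Y)$. The same concatenation minimizes the variation transverse to each direction. The number of distinct pairwise disjoint curves is bounded.

\subsection{Convexity}

Let $f_\ga(\la)$ and $H_\ga$ be the infima of $\int|dx|$ and $\int|dy|$ over the representatives of $\ga$ on $X_\la$. Then
\begin{equation}\label{eqlength}
\max\{e^tf_\ga(\la),e^{-t}H_\ga\}\leq|\ga|_{g_tX_\la}\leq e^tf_\ga(\la)+e^{-t}H_\ga.
\end{equation}

\begin{lem}\label{lemconvex}
The number $H_\ga$ does not depend on $\la$, and for $\la,\la'\in\cK$
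\begin{equation}\label{eqlip}
f_\ga(\la')\leq f_\ga(\la)+C|\la-\la'|\,(f_\ga(\la)+H_\ga).
\end{equation}
If $H_\ga>0$, then for every $\eta>0$ the set $S=\{\la\in E\cap\RR^d_+;\ f_\ga(\la)\leq\eta\}$ lies within distance $C\eta/H_\ga$ of a hyperplane of $E$. The constants do not depend on $\ga$.
\end{lem}

\begin{demo}
For $\la'$ close to $\la$ the two surfaces have a common triangulation. The piecewise affine map between them preserves $dy$, and changes $dx$ by at most $C|\la-\la'|(|dx|+|dy|)$. Hence $H_\ga$ is constant, and (\ref{eqlip}) follows by Gronwall's inequality along the segment from $\la$ to $\la'$.

Next we show that $f_\ga$ is convex on $\RR^d_+$. The curve determines a cyclically reduced sequence $\xi_1,\dots,\xi_n$ of crossings with the sides of the polygon. Removing a backtracking crossing does not increase the horizontal variation, so we may use representatives with exactly these crossings. Let $p_j\in[0,\la_{\xi_j}]$ be the horizontal distance of the $j$-th crossing from the left end of its side. The polygon is the region between two graphs. Therefore the least horizontal variation of an arc between two consecutive crossings is the absolute value of the difference of their abscissas. This difference is a linear function of $(\la,p)$. So $f_\ga(\la)$ is the minimum over $p$ of a convex function on the convex set $\{(\la,p);\ 0\leq p_j\leq\la_{\xi_j}\}$, and it is convex.

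Suppose that $\la$ and $\la+s\tau$ both belong to $S$. Let $(x_j,y_j)$ be the holonomies of the saddle connections in the shortest representative of $\ga$ on $X_\la$. Since $X_{\la+s\tau}=u_sX_\la$, we have
$$
|s|H_\ga=\sum_j|sy_j|\leq\sum_j|x_j|+\sum_j|x_j+sy_j|=f_\ga(\la)+f_\ga(\la+s\tau)\leq2\eta.
$$
Thus $S$ and $S+(3\eta/H_\ga)\tau$ are disjoint convex subsets of $E$. An affine function with unit gradient which separates them has oscillation at most $3\eta|\tau|/H_\ga$ on $S$.
\end{demo}

\subsection{Isolated curves}

\begin{lem}\label{lemisolated}
There are $M$, $C_1\geq1$ and $\rho_1\leq1/C_1$ with the following property. Suppose that $\sys(Y)<\ep$ and that $\Theta=(\rho_1/\ep)^{1/M}$ is large enough. Then there are $i\in\{0,\dots,M-1\}$ and a curve $\ga$ such that $|\ga|_Y\leq C_1\ep\Theta^i$, and every curve which cannot be made disjoint from $\ga$ has length at least $\ep\Theta^{i+1}/2$.
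\end{lem}

\begin{demo}
Let $N_\rho$ be the closed $\rho$-neighborhood of $\Sigma$. Its area is at most $C\rho^2$ and its boundary has length at most $C_1\rho$, because the total cone angle is fixed. Choose $\rho_1$ so that $N_{\rho_1}\neq Y$. The Voronoi graph of $\Sigma$ has a bounded number of vertices and edges, and the distance to $\Sigma$ has at most one critical point in each edge (see \cite[\S4]{ms}). So there is a bounded number of critical values. For $M$ large we find $i<M$ such that, with $\rho=\ep\Theta^i$, the interval $[\rho,\Theta\rho]$ contains none of them. Then each boundary component of $N_\rho$ is a simple closed curve, and it bounds on its outer side an annulus of width $(\Theta-1)\rho$ without singularities.

Let $N'$ be the component of $N_\rho$ containing a saddle connection shorter than $\ep$, and let $\ga$ be a boundary component of $N'$. Suppose that $\ga$ bounds a disc $D$ with at most one singularity. The disc cannot contain $N'$, because a saddle connection either joins two singularities or is a non-contractible loop. So $D$ contains the outer annulus of $\ga$. All cone angles are at least $2\pi$, so every point of $D$ is within distance $C_1\rho$ of $\ga$. This is absurd for $\Theta$ large. Hence $\ga$ is a curve. Any curve which cannot be made disjoint from it has to cross the outer annulus.
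\end{demo}

\subsection{Non-divergence}

\begin{prop}\label{propnondiv}
Let $t_0\geq0$. Let $\mu$ be a probability measure on $\cK$ which satisfies (\ref{eqfriendly}) for all $\rho\leq e^{-2t_0}$. Then for $t\geq t_0$ and $\ep>0$
$$
\mu\{\la;\ \sys(g_tX_\la)<\ep\textrm{ and }\sys(g_{t_0}X_\la)\geq2e^{t_0-t}\}\leq C\ep^\kappa,
$$
where $C$ and $\kappa>0$ depend only on $\pi$, $\cK$, $C_0$ and $\kappa_0$.
\end{prop}

\begin{demo}
We may assume that $\Theta=(\rho_1/\ep)^{1/M}$ is large. Fix $i<M$ and put $\rho=\ep\Theta^i$. Let $A_\ga$ be the set of $\la$ in the support of $\mu$ such that $\sys(g_{t_0}X_\la)\geq2e^{t_0-t}$ and the pair $(i,\ga)$ satisfies the conclusion of Lemma \ref{lemisolated} on $g_tX_\la$. It is enough to prove that $\sum_\ga\mu(A_\ga)\leq C\Theta^{-\kappa_0}$.

Let $\la\in A_\ga$. By (\ref{eqlength}) at time $t$ we have $f_\ga(\la)\leq C_1\rho e^{-t}\leq e^{-t}$. Then (\ref{eqlength}) at time $t_0$ gives $H_\ga\geq e^{2t_0-t}\geq f_\ga(\la)$. For a small constant $c_1$ set
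$$
R_\ga=c_1\Theta\rho\,e^{-t}/H_\ga,
$$
so that $R_\ga\leq e^{-2t_0}$. By (\ref{eqlength}) and (\ref{eqlip}),
\begin{equation}\label{eqpersist}
|\ga|_{g_tX_{\la'}}\leq2C_1\rho+Cc_1\Theta\rho<\Theta\rho/2
\quad\textrm{ for all }\la'\in\cK\textrm{ with }|\la'-\la|\leq R_\ga.
\end{equation}
On the other hand, by Lemma \ref{lemconvex} the set $A_\ga$ lies within distance $CR_\ga/\Theta$ of a hyperplane. Choose a maximal $R_\ga$-separated subset $P_\ga$ of $A_\ga$. The two inequalities in (\ref{eqfriendly}) give
$$
\mu(A_\ga)\leq C\Theta^{-\kappa_0}\sum_{\la\in P_\ga}\mu\big(B(\la,R_\ga/2)\big).
$$

It remains to see that the balls $B(\la,R_\ga/2)$, for all $\ga$ and all $\la\in P_\ga$, have bounded overlap. Those with the same $\ga$ are disjoint. Suppose that $B(\la,R_\ga/2)$ meets $B(\la',R_{\ga'}/2)$, where $R_{\ga'}\leq R_\ga$. Then (\ref{eqpersist}) applies to $\la'$. Since $\la'\in A_{\ga'}$, the curves $\ga$ and $\ga'$ can be made disjoint. So the balls containing a given point belong to pairwise disjoint curves, and their number is bounded.
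\end{demo}

\subsubsection*{Proof of Theorem \ref{thmfriendly}}

Take for $\cK$ the convex hull of the support, and take $t_0$ so large that (\ref{eqfriendly}) holds for $\rho\leq e^{-2t_0}$. For $t$ large the second condition in Proposition \ref{propnondiv} holds on all of $\cK$. For bounded $t$ the systole is bounded below. This proves (\ref{eqnondiv}).

The measure $\mu$ vanishes on hyperplanes, so almost every $T_\la$ has no connections. By (\ref{eqnondiv}) and Fatou's Lemma, almost surely $\sys(g_tX_\la)$ does not tend to zero. Masur's criterion \cite{mas92} then gives unique ergodicity. By the Borel-Cantelli Lemma, almost surely
\begin{equation}\label{eqpoly}
\sys(g_tX_\la)\geq t^{-2/\kappa}\quad\textrm{ for all large }t.
\end{equation}
If $(\be,\al,n)$ satisfies (\ref{eqkhin}), then Lemma \ref{lemtriples} with $e^{2t}=n/\varphi(n)$ gives $\sys(g_tX_\la)\leq C\sqrt{n\varphi(n)}$. For the sequence in the statement the right hand side is at most $Ct^{-5/(2\kappa)}$. So $n$ is bounded. \hfill$\Box$

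\section{Equidistribution}

\subsection{Digits and Teichm\"uller time}

Let $\mu$ be a digit measure on $E$. We regard $\la$ as a random variable on the space of sequences of digits, with probability $\PP$. A \emph{cylinder of level $k$} is obtained by fixing the first $k$ digits, and $\cF_k$ is the sigma-algebra generated by these cylinders. Conditioned on such a cylinder, the law of $\la$ is a translate of $\mu$ scaled by $r^k$. It is again a digit measure, and it is smooth if $\mu$ is. Almost every point lies in a cylinder whose image is a compact subset of $\RR^d_+$. Hence in Sections 4 and 5 we may assume that $\mu$ is supported in $\cK$.

By \cite[Theorem 2.3]{klw} the measure $\mu$ satisfies (\ref{eqfriendly}) for $\rho\leq1$. So the conditional measures of level $k$ satisfy it for $\rho\leq r^k$, with the same constants. Define
$$
t_k=\frac k2\log(1/r)
\quad\textrm{ and }\quad
Y_k=Y_k(\la)=g_{t_k}X_\la.
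$$
By (\ref{eqnorms}), if $\la$ and $\la'$ lie in the same cylinder of level $k+j$, with $j\geq0$, then
\begin{equation}\label{eqdiam}
\dist\big(Y_k(\la),Y_k(\la')\big)\leq Cr^j.
\end{equation}

From now on $m=m(k)=\lceil D\log k\rceil$, where the constant $D$ is taken large enough in each application. We call a function $F:\widetilde\cH\to[0,1]$ \emph{$L$-regular} if $|F(Y+v)-F(Y)|\leq L\|v\|_Y$ for all real $v$ with $\|v\|_Y\leq1/2$. In that case $F\circ u_s$ is $C(1+|s|)(1+L)$-regular. If $L$ is at most a fixed power of $k$, then for $D$ large $F(Y_k)$ oscillates by at most $k^{-2}$ on each cylinder of level $k+m$.

\begin{lem}\label{lemlaw}
Suppose that $|Z_k|\leq C\log k$, and that $Z_k$ differs by at most $k^{-2}$ from an $\cF_{k+m}$-measurable variable. Then almost surely
$$
\lim_{n\to\infty}\frac1n\sum_{k\leq n}\big(Z_k-\EE[Z_k|\cF_{k-m}]\big)=0.
$$
\end{lem}

\begin{demo}
We may assume that $Z_k$ is $\cF_{k+m}$-measurable. The terms of indices $k<k'$ are orthogonal when $k+m(k)\leq k'-m(k')$. So the sum has variance at most $Cn\log^3n$. Chebyshev's inequality and the Borel-Cantelli Lemma give convergence along the squares. Between two consecutive squares the sum changes by $O(\sqrt n\log n)$.
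\end{demo}

We write $\overline{\rm dens}$ for the upper density of a set of integers.

\begin{prop}\label{proptight}
Almost surely $\overline{\rm dens}\{k;\ \sys(Y_k)<\ep\}\leq C\ep^\kappa$ for all $\ep>0$.
\end{prop}

\begin{demo}
It is enough to consider rational $\ep$. The function
\begin{equation}\label{eqcutoff}
F_\ep(Y)=\min\big\{1,\big(1-\log(\sys(Y)/\ep)\big)^+\big\}
\end{equation}
is $2$-regular. It equals $1$ where $\sys<\ep$ and vanishes where $\sys\geq3\ep$. By (\ref{eqpoly}) and (\ref{eqdiam}), almost surely for all large $k$ the inequality $\sys(Y_{k-m})\geq2r^{m/2}$ holds on the whole cylinder of level $k-m$ containing $\la$. Proposition \ref{propnondiv}, applied to the conditional measure with $t_0=t_{k-m}$, gives $\EE[F_\ep(Y_k)|\cF_{k-m}]\leq C\ep^\kappa$. We conclude by Lemma \ref{lemlaw}.
\end{demo}

\subsection{Avoiding affine invariant submanifolds}

Let $\cN$ be the preimage in $\widetilde\cH$ of an affine invariant submanifold different from $\cH$. For a linear subspace $W\subset\RR^d$ set
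$$
a_W(Y)=\min_{w\in W}\|\re Y-w\|_Y
\quad\textrm{ and }\quad
b_W(Y)=\min_{w\in W}\|\im Y-w\|_Y.
$$
By (\ref{eqnorms}), along a Teichm\"uller trajectory $a_W$ is non-decreasing and $b_W$ is non-increasing, and $b_W(g_tY)\geq e^{-2t}b_W(Y)$ for $t\geq0$.

We say that $W$ is a \emph{sheet at $Y$} if some $Y+v$, with $\|v\|_Y<1/8$, lies on a branch of $\cN$ modelled on $W\otimes\CC$. Since $\cN$ is closed and linear, this branch then contains every $Y+v'$ with $\|v'\|_Y<1/2$ and periods in $W\otimes\CC$. We need two remarks.
\begin{itemize}
\item
For $Y$ in a bounded set, the total number of sheets at the surfaces within a given distance of $Y$ is bounded. This is because $\cN$ is properly immersed and $\dist$ is complete.
\item
If $a_W+b_W\leq1/16$ along a segment of trajectory, and $W$ is a sheet at one of its points, then it is a sheet at all of them. Indeed at such a point the branch contains some $Y+v$ with $\|v\|_Y\leq1/16$. As $\cN$ is invariant, $W$ stays a sheet for a definite time in both directions.
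\end{itemize}

\begin{lem}\label{lemexpand}
For every bounded set $K_0$ there are $C,c>0$ with the following property. Suppose that $j\leq k$, that $Y_k\in K_0$ and that $a_W(Y_k)\leq c$. If $Y_i\in K_0$ for $n$ indices $i\in[j,k]$, then $a_W(Y_j)\leq Ce^{-cn}a_W(Y_k)$.
\end{lem}

\begin{demo}
Put $a=a_W(Y_k)$ and $t=t_k-t_j$, and let $w\in W$ realize the minimum at $Y_k$. Write
$$
\re Y_k-w=c_1\re Y_k+c_2\im Y_k+v,
$$
with $v$ balanced. Since $K_0$ is bounded, $|c_1|$, $|c_2|$ and $\|v\|_{Y_k}$ are at most $Ca$. In particular $|c_1|\leq1/2$. As $\re Y_k=e^t\re Y_j$, we get $a_W(Y_j)\leq2e^{-t}\|c_2\im Y_k+v\|_{Y_j}$. Now $\|\im Y_k\|_{Y_j}\leq e^{-t}$. Moreover $\|v\|_{Y_j}\leq Ce^{t-cn}a$, by Lemma \ref{lemforni} applied to the closure of $\bigcup_{0\leq s\leq t_1}g_sK_0$.
\end{demo}

\begin{prop}\label{propavoid}
For every bounded set $K_0$, almost surely
$$
\lim_{\delta\to0}\overline{\rm dens}\{k;\ Y_k\in K_0\textrm{ and }\dist(Y_k,\cN)<\delta\}=0.
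$$
\end{prop}

\begin{demo}
Let $K$ be a bounded set containing $K_0$ and all $X_\la$ with $\la\in\cK$. If $Y_j\in K$, let $R_j$ be the maximum of $\log^+(b_W/a_W)(Y_j)$ over the sheets $W$ at $Y_j$. If $Y_j\notin K$, or if there is no sheet, put $R_j=0$. There are countably many sheets, and almost surely $\la$ belongs to none of them. So $R_j$ is finite. We first prove that almost surely, for every integer $n$,
\begin{equation}\label{eqtail}
\limsup_{J\to\infty}\frac1J\sum_{j\leq J}(R_j-n)^+\leq C_Ke^{-\kappa_0n}.
\end{equation}

Consider a cylinder of level $j$ containing a point $\la_0$ with $Y_j(\la_0)\in K$. By (\ref{eqdiam}), a bounded number of sheets $W$ occur on the cylinder. If $\tau\in W$ then $b_W=0$. Otherwise choose a linear form $\ell$ which vanishes on $W$, has norm one with respect to $\|\cdot\|_{Y_j(\la_0)}$, and takes at $\tau$ the value of the distance from $\tau$ to $W$. On the cylinder we have $a_W(Y_j)\geq ce^{t_j}|\ell(\la)|$ and $b_W(Y_j)\leq Ce^{-t_j}\ell(\tau)$. Since $\tau$ is parallel to $E$, the hyperplane $L=E\cap\ker\ell$ is within distance $|\tau||\ell(\la)|/\ell(\tau)$ of $\la$. Hence
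$$
R_j\leq R_j':=\max_L\log^+\frac{Cr^j}{\dist(\la,L)},
$$
where $L$ ranges over a bounded number of hyperplanes determined by the cylinder. On the other cylinders put $R_j'=0$. By (\ref{eqfriendly}) we have $\PP(R'_j>n|\cF_j)\leq C_Ke^{-\kappa_0n}$. In particular, for a suitable constant $A$, almost surely $R'_j\leq A\log j$ for large $j$. The variable $\min\{R'_j,A\log j\}$ oscillates by at most $j^{-2}$ on cylinders of level $j+m(j)$. So (\ref{eqtail}) follows from Lemma \ref{lemlaw}.

In the rest of the proof the constants $C$ and $c$ depend on $K_0$ but not on $K$. Let $\delta$ be small and let $k$ belong to the set in the statement. There is a sheet $W$ at $Y_k$ with $a_W(Y_k),b_W(Y_k)\leq2\delta$. Let $j\leq k$ be the least index such that $Y_j\in K$ and $b_W(Y_j)\leq1/32$. We say that $k$ is \emph{attached} to $j$. By monotonicity $a_W+b_W\leq1/16$ between $Y_j$ and $Y_k$, so $W$ is a sheet at $Y_j$. If $n$ is the number of indices $i\in[j,k]$ with $Y_i\in K_0$, Lemma \ref{lemexpand} gives
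$$
a_W(Y_j)\leq C\delta e^{-cn}.
$$

There are finitely many sheets at $Y_0$, and $a_W(Y_0)>0$ for each. So finitely many $k$ are attached to $j=0$. If $j>0$, let $j-l_j$ be the previous index at which the trajectory is in $K$. There $b_W>1/32$, so $b_W(Y_j)\geq r^{l_j}/32$. Therefore
$$
cn\leq R_j-\log(1/\delta)+l_j\log(1/r)+C.
$$
Different $k$ attached to $j$ have different $n$. So their number is at most
$$
C\big(R_j-\log(1/\delta)+C\big)^++C(l_j-1).
$$
The sum of $l_j-1$ over $j\leq J$ is at most the number of indices $i\leq J$ with $Y_i\notin K$. By (\ref{eqtail}), the upper density in the statement is at most
$$
C_K'\,\delta^{\kappa_0}+C\,\overline{\rm dens}\{i;\ Y_i\notin K\}.
$$
Let $\delta\to0$, and then enlarge $K$ using Proposition \ref{proptight}.
\end{demo}

\subsection{Approximate invariance under the horocycle flow}

Now assume that $\mu$ is smooth for $\pi$. Let $G_N$ be the set of $\la$ which satisfy (\ref{eqsmooth}) and
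\begin{equation}\label{eqgood}
\|v\|_{g_tX_\la}\leq Ne^{(1-1/N)t}|v|
\quad\textrm{ for all }t\geq0\textrm{ and all real }v\textrm{ with }\te_\la(v)=0.
\end{equation}
Such a $v$ is the sum of a multiple of $\la$ and of a balanced class, and $\|\la\|_{g_tX_\la}\leq e^{-t}$. By Proposition \ref{proptight}, almost every trajectory spends a positive proportion of its time in a bounded set. So Lemma \ref{lemforni} shows that $\bigcup_NG_N$ has full measure. It is therefore enough to prove our theorems on each $G_N$. We fix $N$, and we let $\cE_k\in\cF_{k-m}$ be the union of the cylinders of level $k-m$ which meet $G_N$.

\begin{prop}\label{propinv}
For every $B\geq1$, the following holds if $D$ and then $k$ are large enough. For every $k^B$-regular function $F$ and every $|\sigma|\leq k^B$ we have
$$
\big|\EE[F(u_\sigma Y_k)-F(Y_k)\,|\,\cF_{k-m}]\big|\leq k^{-2}
\quad\textrm{ on }\cE_k.
$$
\end{prop}

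\begin{demo}
Fix a cylinder in $\cE_k$ and a point $\la^*$ of $G_N$ in it. Write $\te=\te_{\la^*}$ and $Y^*=Y_k(\la^*)$. On the cylinder we have $\la-\la^*=r^{k-m}(z-z^*)$, where $z$ has law $\mu$ and $z^*$ is fixed. Decompose
$$
\la-\la^*=r^kS\,\tau+v,
\quad\textrm{ where }\quad
S=r^{-m}\,\frac{\te(z)-\te(z^*)}{\te(\tau)}.
$$
Then $\te(v)=0$, $|S|\leq Cr^{-m}$ and $|v|\leq Cr^{k-m}$. Since $g_{t_k}X_{\la^*+r^kS\tau}=u_SY^*$, we have
$$
Y_k(\la)=u_SY^*+e^{t_k}v.
$$
By (\ref{eqnorms}) and (\ref{eqgood}),
$$
\|e^{t_k}v\|_{u_SY^*}\leq Cr^{-m}\,e^{t_k}\,Ne^{(1-1/N)t_k}\,r^{k-m}=CNr^{-2m}e^{-t_k/N}.
$$
This is exponentially small in $k$. Hence, with an exponentially small error, we may replace $F(Y_k)$ by $F(u_SY^*)$ and $F(u_\sigma Y_k)$ by $F(u_{S+\sigma}Y^*)$. By (\ref{eqsmooth}), the laws of $S$ and $S+\sigma$ are at total variation distance at most $N(Ck^Br^m)^{1/N}$. This is less than $k^{-3}$ for $D$ large.
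\end{demo}

\subsubsection*{Proof of Theorem \ref{thmequi}}

Let $F$ range over a countable family of compactly supported Lipschitz functions from $\cH$ to $[0,1]$ with dense span, and $\sigma$ over the rationals. By Proposition \ref{propinv} and Lemma \ref{lemlaw}, for almost every $\la\in G_N$ the averages of $F(u_\sigma Y_k)-F(Y_k)$ tend to zero. So every weak limit $\nu$ of the measures $n^{-1}\sum_{k\leq n}\delta_{Y_k}$ on $\cH$ is invariant under the horocycle flow. By Proposition \ref{proptight} it is a probability measure. By Proposition \ref{propavoid} it vanishes on each of the countably many proper affine invariant submanifolds.

Every weak limit of the averages in the statement has the form $t_1^{-1}\int_0^{t_1}(g_t)_*\nu\,dt$. It has the same three properties, and it is also invariant under $g_t$. By the theorem of Eskin and Mirzakhani, almost all its ergodic components are the Masur-Veech measure. \hfill$\Box$

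\section{Dichotomy for the Khinchin type condition}

We keep the notation of Section 4, and we prove Theorem \ref{thmkhin} for almost every $\la\in G_N$. Such a $\la$ belongs to $\cE_k$ for all $k$.

\subsection{The convergent case}

\begin{lem}\label{lemsharp}
For $D$ large, for all large $k$ and all $\ep\geq1/k$ we have
$$
\PP\big(\cE_k\cap\{\sys(Y_k)<\ep\}\big)\leq C\ep^2.
$$
\end{lem}

\begin{demo}
We may assume $\ep\leq1/3$. Let $B$ be a large constant and define $t$ by $e^{2t}=k^B$. Put $Y'=g_{t_k-t}X_\la$, so that $u_{sk^B}Y_k=g_tu_sY'$. Apply Proposition \ref{propinv} to the function $F_\ep$ in (\ref{eqcutoff}), and average over $\sigma=sk^B$ with $s\in[0,1]$. The probability in the statement is at most
$$
k^{-2}+\EE\big[\leb\{s\in[0,1];\ \sys(g_tu_sY')<3\ep\}\big].
$$
By (\ref{eqnondiv}) we have $\sys(Y')\geq k^{-2/\kappa}$ outside a set of probability $Ck^{-2}$. In that case Lemma \ref{lemhoro} applies, provided $B$ is large enough. The resulting bound is $C(k^{-2}+\ep^2)$.
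\end{demo}

Suppose that $\varphi$ is non-increasing and summable. By Cauchy's condensation test the sequence
$$
\ep_k=\max\{e^{t_k}\varphi(\lceil e^{t_k}\rceil),\,k^{-2}\}
$$
is summable. Let $k'$ be the least integer with $t_{k'}\geq t_k+\frac12\log(1/\ep_k)$. For large $k$ we have $k'\geq k$, so $\sqrt{\ep_k}\geq1/k'$. If a triple with $e^{t_k}\leq n<e^{t_{k+1}}$ satisfies (\ref{eqkhin}), then Lemma \ref{lemtriples} gives $\sys(Y_{k'})\leq C\sqrt{\ep_k}$. By Lemma \ref{lemsharp}, this event has probability at most $C\ep_k$ within $\cE_{k'}$. The Borel-Cantelli Lemma gives the first part of Theorem \ref{thmkhin}.

\subsection{The divergent case}

Suppose that $n\varphi(n)$ is non-increasing and $\sum\varphi(n)=\infty$. Fix a pair $(\be,\al)$.

\subsubsection{The target}

The Khinchin Theorem for Lebesgue measure \cite{mar}, with $\varphi(n)=1/n$, and part (3) of Lemma \ref{lemtriples} give a surface in $\cH$ with saddle connections of every type. This property does not depend on how the half-discs are labelled. Choose one saddle connection of each type. They persist on a compact neighborhood of the surface, and under rescaling and the flow $g_t$. Enlarge the neighborhood by rescaling it, so that its interior meets all the relevant levels of the area, and by applying $g_{-t}$ for $0\leq t\leq t_1$. Let $O\subset\widetilde\cH$ be the preimage of the resulting compact set. By Theorem \ref{thmequi}, almost surely
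\begin{equation}\label{eqvisits}
\{k;\ Y_k\in O\}\textrm{ has positive lower density.}
\end{equation}

Each $Y\in O$ has a chosen saddle connection of type $(\be,\al)$. If $(x,y)$ is its holonomy, then $|x/y|\leq\sigma_0$ for some constant $\sigma_0$, and the saddle connection is vertical on $u_{-x/y}Y$. Let $V$ be the set of all the surfaces $u_{-x/y}Y$ obtained in this way. Up to deck transformations, these surfaces with their vertical saddle connections form a compact family. Hence there are a bounded set $K$ and a constant $C_2$ such that, for small $\ep$, every $Y$ with $\dist(Y,V)<\ep$ belongs to $K$ and has a clear saddle connection of type $(\be,\al)$ with
\begin{equation}\label{eqhit}
|x|\leq C_2\ep
\quad\textrm{ and }\quad
1/C_2\leq y\leq C_2.
\end{equation}

Put $n_k=\lceil C_3e^{t_k}\rceil$ and $\ep_k=c_3\min\{n_k\varphi(n_k),1/k\}$, with $C_3$ large and then $c_3$ small. Suppose that $k$ is large and $\dist(Y_k,V)<\ep_k$. By (\ref{eqhit}) and Lemma \ref{lemtriples} there is a reduced triple $(\be,\al,n)$ with $ce^{t_k}\leq n\leq n_k$ and
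$$
|T^nu^b_\be-u^t_\al|\leq C_2\ep_ke^{-t_k}<\varphi(n_k)\leq\varphi(n).
$$
So it is enough to prove that $\dist(Y_k,V)<\ep_k$ for infinitely many $k$.

The sequence $\ep_k$ is non-increasing, and $\sum\ep_k=\infty$ by condensation. Therefore
\begin{equation}\label{eqdiverge}
\sum_{k\in S}\ep_k=\infty\quad\textrm{ for every set }S\textrm{ of positive lower density.}
\end{equation}
The indices with $\ep_k<k^{-2}$ contribute a finite sum. We omit them from all the sums below.

\subsubsection{Separating the visits to the target}

Proposition \ref{propinv} gives independence only for indices which are about $m$ apart. We therefore disregard a visit to the target when it comes soon after a deep excursion. Define
$$
\Phi_k(Y)=\min\Big\{1,\ \log^+\Big(k^{1/4}\min_{0\leq t\leq t_{4m}}\sys(g_{-t}Y)\Big)\Big\}.
$$
For real $v$ we have $g_{-t}(Y+v)=g_{-t}Y+e^{-t}v$ and $\|e^{-t}v\|_{g_{-t}Y}\leq\|v\|_Y$. So $\Phi_k$ is $2$-regular, whatever the value of $D$. The function
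$$
F_k(Y)=\Phi_k(Y)\,\big(1-\dist(Y,V)/\ep_k\big)^+
$$
is then $k^3$-regular. Choose $D$ so that Proposition \ref{propinv} holds with $B=3$. Put $\sigma_1=\sigma_0+1$ and
$$
Z_k=1_{\cE_k}F_k(Y_k),
\qquad
Z_k'=1_{\cE_k}\min\Big\{\ep_k,\ \frac1{2\sigma_1}\int_{-\sigma_1}^{\sigma_1}F_k(u_\sigma Y_k)\,d\sigma\Big\}.
$$
Proposition \ref{propinv} gives
\begin{equation}\label{eqcompare}
\EE[Z_k|\cF_{k-m}]\geq\EE[Z'_k|\cF_{k-m}]-k^{-2}.
\end{equation}

\begin{lem}\label{lemlower}
For almost every $\la\in G_N$ we have $\sum Z'_k=\infty$.
\end{lem}

\begin{demo}
We have $g_{-t}u_\sigma=u_{\sigma e^{-2t}}g_{-t}$. So $\Phi_k(u_\sigma Y_k)=1$ for all $|\sigma|\leq\sigma_1$, unless $\sys(Y_j)<Ck^{-1/4}$ for some $j\in[k-4m,k]$. By (\ref{eqnondiv}) this exceptional event has probability $P_k\leq Cmk^{-\kappa/4}$. Since $\sum P_k/k<\infty$, Kronecker's Lemma shows that the exceptional indices almost surely have density zero.

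If $k$ is not exceptional and $Y_k\in O$, then $\dist(u_\sigma Y_k,V)\leq\ep_k/2$ for all $\sigma$ in an interval of length $\ep_k$. Hence $Z'_k\geq c\ep_k$. We conclude by (\ref{eqvisits}) and (\ref{eqdiverge}).
\end{demo}

Divide the large integers into consecutive blocks $J_1,J_2,\dots$, where the block which begins at $k$ has length $3m(k)$. Set $S_i=\sum_{k\in J_i}Z_k$ and $S'_i=\sum_{k\in J_i}Z'_k$.

\begin{lem}\label{lemblocks}
The variables $S_i$ and $S'_i$ are uniformly bounded.
\end{lem}

\begin{demo}
For $S'_i$ this follows from $\ep_k\leq1/k$. Let $k<k'$ be in the same block, with $Z_k>0$ and $Z_{k'}>0$. By (\ref{eqhit}) we have $\sys(g_tY_k)\leq C(e^t/k+e^{-t})$ for $t\geq0$. So there is a constant $C_4$ such that $g_tY_k\notin K$ for $C_4\leq t\leq\frac12\log k$. Since $Y_{k'}\in K$, either $t_{k'}-t_k<C_4$ or $t_{k'}-t_k>\frac12\log k$. In the second case the trajectory passes between the two times through a surface with systole at most $Ck^{-1/2}$. Then $\Phi_{k'}(Y_{k'})=0$, which is absurd. So a bounded number of terms of $S_i$ are non-zero.
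\end{demo}

\subsubsection{End of the proof}

Let $\cG_i=\cF_j$, where $j$ is the minimum of $k-m(k)$ over $J_i$. For $D$ large, the variables $S_i$ and $S'_i$ differ from $\cG_{i+2}$-measurable variables by errors which are uniformly summable in $i$.

We use L\'evy's conditional form of the Borel-Cantelli Lemma: for a uniformly bounded, non-negative, adapted sequence, the series and the series of conditional expectations almost surely converge or diverge together. By Lemma \ref{lemblocks} it applies to the even and to the odd indices $i$ separately. Lemma \ref{lemlower} then gives $\sum\EE[S'_i|\cG_i]=\infty$ almost surely on $G_N$. By (\ref{eqcompare}) also $\sum\EE[S_i|\cG_i]=\infty$, and so $\sum S_i=\infty$. Thus $Z_k>0$, and in particular $\dist(Y_k,V)<\ep_k$, for infinitely many $k$. This holds for each of the finitely many pairs $(\be,\al)$, which completes the proof of Theorem \ref{thmkhin}. \hfill$\Box$

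\section{Main technical result}

Here we prove Proposition \ref{propsmooth}. We use the following case of \cite[Theorem 6.2]{sh19}.

\begin{thmnonnum}[Shmerkin]
Let $\nu$ be the law of $\sum_{n\geq0}\rho^ny_n$, where $0<\rho<1$ and the $y_n$ are independent and uniform in a set of at least $1/\rho$ real numbers. Suppose that for some $A$, and for infinitely many $n$, the sums $\sum_{j<n}\rho^jy_j$ associated to distinct words are $e^{-An}$-separated. Then the $L^2$-dimension of $\nu$ is one. Equivalently, for every $\ep>0$ we have $\int_{|\omega|\leq R}|\widehat\nu(\omega)|^2d\omega\leq C_\ep R^\ep$ for all $R\geq1$.
\end{thmnonnum}

\subsection{Preliminary facts}

In both cases of the proposition, $\mu$ is the convolution of a probability measure with a digit measure $\mu'$, of ratio $r$ and digits $\cD'$, such that $|\cD'|r>1$ and
\begin{equation}\label{eqsep}
\Big|\Omega\sum_{j<n}r^j(a_j-a_j')\Big|\geq cr^n
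\quad\textrm{ for distinct words }a,a'\in(\cD')^n.
\end{equation}
In case (a) take $\mu'=\mu$. In case (b) choose $2g$ independent columns of $\Omega$, and let $\mu'$ be $\nu^{\otimes2g}$ on the corresponding coordinate subspace. In both cases $\Omega$ is injective on the span of the digits, and (\ref{eqsep}) follows from the open set condition. Since $|\cD'|r>1$, (\ref{eqsep}) shows that the points $\Omega a$, $a\in\cD'$, are not collinear. So there are two differences of digits $v_1,v_2$ such that $\Omega v_1$ and $\Omega v_2$ are independent.

The measure $\mu$ satisfies (\ref{eqfriendly}). Hence for every $v$ with $\Omega v\neq0$ and every $\ep>0$
\begin{equation}\label{eqdecay}
\mu\{\la;\ |\te_\la(v)|\leq\ep|\Omega v|\}\leq C\ep^{\kappa_0}.
\end{equation}
Indeed $E$ spans $\RR^d$. So the function $\la\mapsto\te_\la(v)$ on $E$ either has gradient comparable to $|\Omega v|$, or is bounded below by $c|\Omega v|$ in absolute value on the support of $\mu$.

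Choose an integer $q$ with $|\cD'|^{q-1}r^q>1$. Write $\mu'=\mu_1*\mu_2$, where $\mu_2$ is the law of the part of $\sum r^na_n$ with $n$ divisible by $q$, and $\mu_1$ is the law of the rest. Let $\mu_{1,\la}$ and $\mu_{2,\la}$ be their images under $\te_\la$.

\begin{lem}\label{lemdim}
For $\mu$-almost every $\la$ the measure $\mu_{1,\la}$ has $L^2$-dimension one.
\end{lem}

\begin{demo}
The measure $\mu_1$ is self-similar, with ratio $r^q$ and $|\cD'|^{q-1}$ digits. There are at most $e^{Cn}$ pairs of distinct words of length $n$ in these digits. By (\ref{eqsep}) and (\ref{eqdecay}), the probability that some pair has projections closer than $e^{-An}$ is at most $Ce^{Cn}(e^{-An}r^{-qn})^{\kappa_0}$. This is summable for $A$ large. So Shmerkin's Theorem applies for almost every $\la$.
\end{demo}

The next lemma is proved by the method of Erd\H os and Kahane.

\begin{lem}\label{lemfourier}
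For $\mu$-almost every $\la$ there is $\kappa_1>0$ such that $|\widehat\mu_{2,\la}(\omega)|\leq|\omega|^{-\kappa_1}$ for all large $|\omega|$.
\end{lem}

\begin{demo}
Put $b=r^{-q}$ and $y_i=\te_\la(v_i)$. Almost surely $y_1\neq0$, so we may fix a bound for $|y_2/y_1|$ and consider only the $\la$ which satisfy it. The product formula for the Fourier transform gives
$$
|\widehat\mu_{2,\la}(\omega)|\leq\prod_{n\geq0}\Big(1-c\max_{i=1,2}\dist(\omega b^{-n}y_i,\ZZ)^2\Big).
$$
Let $b^J\leq|\omega y_1|<b^{J+1}$. For $0\leq j\leq J$ let $P_j$ and $Q_j$ be the integers nearest to $\omega y_1b^{j-J}$ and $\omega y_2b^{j-J}$. Call $j$ \emph{large} if one of the two errors is at least $1/(2b+2)$. Fix a small $\delta>0$. If there are more than $\delta J$ large indices, the product is at most $e^{-c\delta J}$. So it is enough to show that almost surely, for large $J$, no $\omega$ has at most $\delta J$ large indices.

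The pair $(P_0,Q_0)$ takes a bounded number of values. Given $(P_j,Q_j)$, the next pair takes at most $(b+2)^2$ values. It is determined if neither $j$ nor $j+1$ is large, because then $|P_{j+1}-bP_j|<1/2$ and $|Q_{j+1}-bQ_j|<1/2$. So sequences with at most $\delta J$ large indices give at most $Ce^{\eta(\delta)J}$ pairs $(P_J,Q_J)$, where $\eta(\delta)\to0$ as $\delta\to0$. This set of pairs can be chosen independently of $\la$. For the vector $v=P_Jv_2-Q_Jv_1$ we have
$$
|\te_\la(v)|=|P_Jy_2-Q_Jy_1|\leq C
\quad\textrm{ and }\quad
|\Omega v|\geq cb^J.
$$
By (\ref{eqdecay}), the probability that this happens for one of these pairs is at most $Ce^{\eta(\delta)J}b^{-\kappa_0J}$. It is summable for $\delta$ small.
\end{demo}

\subsection{Proof of Proposition \ref{propsmooth}}

Let $\la$ satisfy the two lemmas, with $\kappa_1\leq1$, and let $\mu_\la$ be the image of $\mu$ under $\te_\la$. We have $|\widehat\mu_\la|\leq|\widehat\mu_{1,\la}||\widehat\mu_{2,\la}|$. Summing over dyadic ranges of $\omega$ we get
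$$
\int|\widehat\mu_\la(\omega)|^2(1+|\omega|)^{\kappa_1}d\omega<\infty.
$$
So $\mu_\la$ has a density $p_\la$ with $\|p_\la(\cdot+s)-p_\la\|_{L^2}\leq C_\la|s|^{\kappa_1/2}$. The density has compact support, so (\ref{eqsmooth}) follows. \hfill$\Box$

\end{document}
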